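\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\OO}{\mathcal O}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}
\title{Vanishing cycles and Severi varieties of blow-ups of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a surface acquires a node, a general curve of given genus tends to a curve of the same genus carrying rational tails on the vanishing cycle. Brugall\'e compared Welschinger invariants by means of this degeneration. We apply it to the Severi problem. On the blow-up of the plane at any number of general points, we prove that Severi varieties of every genus are irreducible for all classes of anticanonical degree at least $3$ with at most eight multiplicities larger than $2$. The monodromy on the nodes is the full symmetric group. We also settle the Severi problem for del~Pezzo surfaces of degree $1$, general or not, where exactly two exceptions occur.
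\end{abstract}
\maketitle
\tableofcontents

All varieties are complex. Given a class $\beta$ on a smooth projective rational surface $Y$, we put $c(\beta)=-K_Y\cdot\beta$ and write $p_a(\beta)$ for its arithmetic genus. The \emph{genus} of an integral curve is its geometric genus. The \emph{Severi variety} $V_{\beta,g}(Y)$ is the closure in $|\beta|$ of the set of integral curves of genus $g$.

We denote by $X_n$ the blow-up of $\PP^2$ at $n$ very general points $p_1,\dots,p_n$, and by $(d;m_1,\dots,m_n)$ the class $dL-\sum m_iE_i$. A \emph{line} is a $(-1)$-curve, and a \emph{conic class} is the fiber class of a $\PP^1$-fibration. A curve is \emph{tacnodal} if it is integral and rational, with one ordinary tacnode and only nodes otherwise.

\section{Introduction}

Harris \cite{Har} proved that Severi varieties of the plane are irreducible. On $X_n$ the same question concerns plane curves of given degree and genus with multiple points at prescribed positions. We attack it by moving these positions until a $(-2)$-curve appears.

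Informally, the degeneration looks as follows. Let a family of surfaces $S_t$ specialize to a surface $S_0$ containing a $(-2)$-curve $E$, which represents the vanishing cycle. A general curve of a Severi variety of $S_t$ tends to $C+kE$, where $C$ is integral of the same genus and the $k$ copies of $E$ are attached to $C$ as rational tails. Each such configuration is smoothed in exactly one way. In \cite{Bru}, this description relates the curves on two real smoothings of one nodal surface.

We extract two other consequences from it. The tails carry no homology, so a degeneration of the Jacobian of $C$ can be transported from $S_0$ to $S_t$. The smoothing is unique, so components of Severi varieties are not permuted when one turns around $S_0$.

\begin{thm}\label{thm:main}
Let $n\ge0$, and let $\beta=(d;m_1,\dots,m_n)$ be the class of an integral curve on $X_n$ such that
\[
3d-\sum m_i\ge3\qquad\text{and}\qquad m_i\le2\quad\text{for } i\ge9.
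\]
Then for every $0\le g\le p_a(\beta)$, the variety $V_{\beta,g}(X_n)$ is irreducible of dimension $c(\beta)+g-1$. Its general member is nodal, and the monodromy on the nodes is the full symmetric group.
\end{thm}

There is no condition on the number of points, on the number of nodes, or on the first eight multiplicities. For $n=8$ the points need not be general.

\begin{thm}\label{thm:dp}
Let $S$ be any del~Pezzo surface of degree $1$. Then $V_{\beta,g}(S)$ is empty or irreducible, unless $g=0$ and $\beta\in\{-K_S,-2K_S\}$.
\end{thm}

Both exceptions occur, see Example \ref{ex}. Del~Pezzo surfaces of higher degree are covered by blowing up general points.

\begin{rem}
For fixed $\beta$, the conclusion of Theorem \ref{thm:main} is a constructible condition, so it holds on a dense Zariski open set of configurations. We do not treat classes with nine or more multiplicities larger than $2$ (unless a Cremona transformation removes this feature), nor classes with $c(\beta)\le2$ when $n\ge9$.
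\end{rem}

\bigskip
\noindent{\bf Context and relation to other works.}
Irreducibility in every genus was proved by Ran \cite{Ran} for $X_1$ and by Tyomkin \cite{Tyo} for Hirzebruch surfaces. Christ, He and Tyomkin \cite{CHT} proved it for a large class of toric surfaces, which contains $X_n$ for $n\le3$. Testa \cite{Tes} treated rational curves for $n\le8$, see also \cite{BLRT}, and we use his theorem. For arbitrary $n$, the criteria of \cite{GLS,Kei} bound the number of nodes. To our knowledge the literature does not cover all genera for $n\ge4$, nor rational curves of arbitrary degree for $n\ge9$.

The description of limits along a $(-2)$-curve is due to Abramovich--Bertram \cite{AB} and Vakil \cite{Vak}, and was developed in \cite{BP,Bru}. The plan of first lowering the genus and then computing the monodromy is that of \cite{Har}. Fixing the intersection with a curve until this curve splits off comes from \cite{CH}. The forms used in Proposition \ref{prop:split} are those of the integrable system attached to a Poisson surface \cite{DM}. Lemma \ref{lem:purity} is in the spirit of \cite{dJO}, but allows a singular base. Connectedness in codimension one, used in Section \ref{sec:dp}, was applied to Severi varieties of K3 surfaces in \cite{BLC}.

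\bigskip
\noindent{\bf Organization of the paper.}
Section \ref{sec:prel} gathers facts from deformation theory. In Section \ref{sec:genus} we lower the genus on del~Pezzo surfaces, and in Section \ref{sec:mon} we compute the monodromy for classes that meet every line at least three times. Further points are added in Section \ref{sec:walls}, which ends with the proof of Theorem \ref{thm:main}. Theorem \ref{thm:dp} is proved in Section \ref{sec:dp}.

\section{Curves on rational surfaces}\label{sec:prel}

\subsection{Preliminaries}
Let $C$ be a general member of an irreducible family of integral curves of genus $g$ on $Y$, and put $c=c(C)$. Let $N_C$ be the normal sheaf of the normalization map. The tangent space to the family injects into $H^0(N_C/\mathrm{torsion})$. This line bundle has degree $2g-2+c-\kappa$, where $\kappa$ is the degree of the ramification of the map. See \cite{CH,DS} for this and for the standard parts of the next lemma.

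\begin{lemma}\label{lem:dim}
\begin{enumerate}
\item If $c\ge1$, the family has dimension at most $c+g-1$, with equality for the components of $V_{C,g}(Y)$. If $g=0$ and $c\le0$, the family is a point.
\item If equality holds and $c\ge2$, then $C$ is immersed and avoids any given finite set. Its branches meet any given curve transversally.
\item If equality holds and $Y$ is a del~Pezzo surface, then $C$ is nodal when $c\ge3$. If $Y=X_8$ and $g=0$, it is nodal for all $c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Only the cases $c\le3$ of (3) need an argument. After blowing up, we may assume $K_Y^2=1$.

If $c=3$, then $N_C$ is very ample, so no two branches are tangent. Suppose that $C$ has a point $p$ of multiplicity at least $3$. An anticanonical curve $A$ through $p$ is integral and $A\cdot C=3$. Hence $A$ is smooth at $p$ and $\OO_A(3p)\simeq\OO_A(C)$, which confines $p$ to a fixed curve. The members with given $p$ then form a family of dimension at least $g+1$. Its tangent vectors are sections of $N_C$ vanishing at three points, that is, sections of a line bundle of degree $2g-2$. This is impossible.

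If $c\le2$, the Hodge index theorem leaves the following classes: lines, conic classes, $-K$, $-K+\Lambda$ with $\Lambda$ a line, and $-2K$. The rational members of $|-K|$ on $X_8$ are nodal. An immersed rational curve of arithmetic genus at most $1$ is nodal. Finally, $|-2K|$ maps $Y$ two-to-one onto a quadric cone, with a smooth irreducible branch curve of genus $4$. Tacnodal members come from hyperosculating planes of this curve, and there are finitely many of them.
\end{proof}

Consider now a family of images of stable maps of genus $g$ and class $\beta$. Write its general member as $\sum_{i=1}^se_i\Gamma_i$ plus rational curves with $c=0$, and assume that $c(\Gamma_i)\ge1$. The genera $g_i$ of the $\Gamma_i$ satisfy $\sum g_i\le g$. By Lemma \ref{lem:dim}, the dimension of the family is at most
\begin{equation}\label{eq:count}
c(\beta)+g-1-\Big[\big(g-\textstyle\sum g_i\big)+(s-1)+\sum(e_i-1)c(\Gamma_i)\Big].
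\end{equation}

The following facts are classical \cite{Tan,Tes,Vak}.

\begin{lemma}\label{lem:smooth}
Let $Y$ be a fiber of a smooth family of rational surfaces over a smooth base $B$.
\begin{enumerate}
\item Let $f$ be a stable map to $Y$ which contracts no component and is an immersion at the nodes. Suppose that its dual graph is a tree with root $C_1$, that $H^1(N_{C_1})=0$, and that $H^1(N_{C'}(y))=0$ for every other component $C'$, where $y$ is the node of $C'$ leading to the root. Then the space of stable maps to the fibers is smooth over $B$ at $f$. If $H^1(N_{C'})=0$ for all components, the nodes can be smoothed independently.
\item Near an integral nodal curve with $c\ge1$, the relative Severi variety of genus $g$ is a union of branches smooth over $B$. There is one branch for each set of $p_a-g$ nodes, namely the nodes that persist along it.
\end{enumerate}
\end{lemma}

We use two known results on a general del~Pezzo surface $S$.
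\begin{itemize}
\item If $c(\beta)\ge2$, then $V_{\beta,0}(S)$ is empty or irreducible \cite{Tes}.
\item If $\beta$ is nef and $\beta^2>0$, then $V_{\beta,0}(S)$ is not empty, see \cite{GLS,Tes}.
\end{itemize}

\subsection{Full classes}
\begin{defi}
A class $\beta$ is \emph{full} on $Y$ if the following hold.
\begin{itemize}
\item[(F1)] $V_{\beta,0}(Y)$ is irreducible, its general member is nodal, and the monodromy on the nodes is the full symmetric group.
\item[(F2)] If $p_a(\beta)\ge2$, then $|\beta|$ contains a tacnodal curve.
\item[(F3)] For all $g$, every component of $V_{\beta,g}(Y)$ contains $V_{\beta,0}(Y)$.
\end{itemize}
\end{defi}

Assume (F1), and let $0\le g\le p_a(\beta)$. The monodromy permutes transitively the branches of Lemma \ref{lem:smooth}(2). Hence exactly one component of $V_{\beta,g}(Y)$ contains $V_{\beta,0}(Y)$. Its general member is nodal, and the stabilizer of a branch acts on the persisting nodes as the full symmetric group. To prove Theorem \ref{thm:main}, it is therefore enough to show that $\beta$ is full.

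\begin{lemma}\label{lem:normal}
Let $(Y_b)$ be a smooth family of rational surfaces over a smooth irreducible base, and let $c(\beta)\ge3$. Suppose that $V_{\beta,0}(Y_b)$ is irreducible with nodal general member for general $b$. Suppose that the monodromy on the nodes is the full symmetric group when $b$ is allowed to vary. If $p_a(\beta)\ge2$, suppose also that some fiber contains a tacnodal curve of class $\beta$. Then \emph{(F1)} and \emph{(F2)} hold on a general fiber.
\end{lemma}
\begin{proof}
We may assume $p_a(\beta)\ge2$. The relative space of maps is smooth over the base at the tacnodal curve. The normal bundle $\OO(c(\beta)-2)$ has a section vanishing at exactly one of the two points above the tacnode. So the tacnodal maps form a hypersurface which is smooth over the base, and a small loop around it transposes two nodes. Hence a general fiber contains a tacnodal curve, and its monodromy group contains a transposition. This group is normal in the monodromy group of the total family, so it is the full symmetric group.
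\end{proof}

\subsection{Rational curves of small degree}
\begin{lemma}\label{lem:small}
\begin{enumerate}
\item Every rational curve on $X_n$ has $c\ge1$.
\item If $p$ is a very general point of a curve $\Theta\subset X_n$, every rational curve on the blow-up of $X_n$ at $p$ has $c\ge0$.
\item A rational curve on $X_n$ with $c=1$ and $m_i\le2$ for all $i\ge9$ is nodal.
\end{enumerate}
\end{lemma}
\begin{proof}
As in \cite{GP}, specialize the $p_i$ to very general points of a smooth cubic $A$. No nonzero class restricts trivially to $A$, so every curve on the special surface meets $A$. A rational curve specializes to a union of rational curves, none of which is $A$. This gives (1). The limit of $\Theta$ meets $A$, so $p$ may also be specialized to a point of $A$. The strict transform of $A$ is then still anticanonical, which gives (2).

For (3) we may assume that $n\ge8$ and that the curve is not one of the $E_i$. As $p_9,\dots,p_n$ vary, its image $\Gamma$ in $X_8$ moves in a family of dimension $\sum_{i\ge9}m_i=c(\Gamma)-1$. By Lemma \ref{lem:dim}(3), $\Gamma$ is nodal.
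\end{proof}

\section{Lowering the genus}\label{sec:genus}

\begin{thm}\label{thm:genus}
Let $S$ be a general del~Pezzo surface, and suppose that $c(\beta)\ge3$ and $g\ge1$. Then every component of $V_{\beta,g}(S)$ contains a component of $V_{\beta,g-1}(S)$.
\end{thm}
The proof is given in Section \ref{sec:proofgenus}.

\subsection{From one limit to a divisor}
Call a stable map $f:C\to Y$ \emph{exposed} if $C$ is not of compact type and $f^*:H^1(f(C);\Q)\to H^1(C;\Q)$ is onto.

\begin{lemma}\label{lem:purity}
Let $\mathcal W$ be an irreducible variety of curves in the fibers of a smooth projective family of surfaces, with general member integral of genus $g$. Suppose that an exposed map $f_0:C_0\to Y$ is a limit of normalizations of general members. Then the normalization $\mathcal W^\nu$ contains a prime divisor around which the monodromy on the homology of the normalized curves has infinite order.
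\end{lemma}
\begin{proof}
Let $\mathcal W^\circ\subset\mathcal W^\nu$ be a dense open set over which the normalizations $C_w$ form a smooth family. Take a punctured arc in $\mathcal W^\circ$ along which they converge to $f_0$, and let $w_0\in\mathcal W^\nu$ be its center. Choose a neighborhood $U$ of $f_0(C_0)$ in the total space of the family of surfaces which retracts onto $f_0(C_0)$. Choose a connected neighborhood $M$ of $w_0$ whose curves all lie in $U$. By normality, $M^\circ=M\cap\mathcal W^\circ$ is connected.

The image of $H^1(U;\Q)$ in $H^1(C_w;\Q)$ is fixed pointwise by $\pi_1(M^\circ)$. For $w$ on the arc, this image equals that of $H^1(C_0;\Q)$, because $f_0$ is exposed. By Poincar\'e duality, $\pi_1(M^\circ)$ therefore fixes pointwise the orthogonal $V^\perp\subset H_1(C_w;\Q)$ of the span $V$ of the vanishing cycles of $C_0$.

Choose an integral symplectic basis $A_i,B_i$ such that
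\[
V\subset\langle A_1,\dots,A_g\rangle\subset V^\perp
\]
and $A_1$ is the vanishing cycle of a non-separating node. The monodromy fixes each $A_i$, so it changes the period matrix $\tau$ by an integral matrix. Thus $q=\exp(2\pi i\tau_{11})$ is a holomorphic function on $M^\circ$ with $0<|q|<1$. By normality it extends to $M$.

By the Picard--Lefschetz formula, a turn around the center of the arc changes $\tau_{11}$ by $\sum k_a(a\cdot B_1)^2\ne0$. Here $a$ runs over the vanishing cycles and $k_a>0$. Hence $q(w_0)=0$. The zero locus of $q$ is then a nonempty hypersurface contained in the algebraic set $\mathcal W^\nu\setminus\mathcal W^\circ$. A small loop around one of its components changes $\tau_{11}$ by a nonzero integer, so its monodromy has infinite order.
\end{proof}

\subsection{Curves on the nodal surface}
Let $S_0$ be the blow-up of $\PP^2$ at six general points of a conic and at two general points of the plane. Let $E$ be the strict transform of the conic, and $\Lambda$ that of the line through the last two points. Then $E$ is a $(-2)$-curve, and all other integral curves on $S_0$ have $c\ge1$. The curve $D=E+\Lambda$ is anticanonical and has two nodes.

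Fix a $2$-form $\Omega$ on $S_0$ with divisor $-D$. Its residue $\rho$ generates $\omega_D$, so it has simple poles at both nodes on both components.

\begin{prop}\label{prop:split}
Let $X$ be a component of $V_{\gamma,g}(S_0)$, with $g\ge1$ and $c(\gamma)\ge2$. Then $X$ contains a one-parameter family of integral curves of genus $g$ whose normalizations converge to an exposed map with image containing $D$.
\end{prop}
\begin{proof}
{\bf Step 1.} Let $\sigma$ be the equation of a general member of $X$. This curve avoids the nodes of $D$. We have $h^0(D,\gamma|_D)=c(\gamma)$, so the sections whose restriction to $D$ is proportional to $\sigma|_D$ define a linear subspace of $|\gamma|$ of codimension at most $c(\gamma)-1$. Its intersection with $X$ contains a closed irreducible subvariety $X'$ of dimension $g$ through $[\sigma]$. The general member of $X'$ is integral of genus $g$ and meets $D$ at fixed smooth points. The members containing $D$ form a hyperplane section of $X'$, hence a nonempty divisor.

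Apply semistable reduction near a general point of this divisor. We obtain a polydisc $M$ with coordinates $(t,s_1,\dots,s_{g-1})$, a finite map from $M$ to $X'$, and a family $\pi:\mathcal C\to M$ of nodal curves of arithmetic genus $g$ with a map $f:\mathcal C\to S_0$. We may assume the following:
\begin{itemize}
\item $\mathcal C$ is smooth, and $\mathcal C_0=\pi^{-1}\{t=0\}$ is a reduced normal crossings divisor;
\item the fibers over $t\ne0$ are the normalizations of the corresponding curves;
\item $\{t=0\}$ is immersed in $|\gamma|$, and its curves contain $D$ and are of constant type.
\end{itemize}

{\bf Step 2.} The form $f^*\Omega$ has logarithmic poles along $f^{-1}(D)$. A component of $f^{-1}(D)$ not contained in $\mathcal C_0$ is contracted to a smooth point of $D$. Write $\Omega=dx\wedge dy/y$ at this point, with $x$ vanishing there. Both $f^*x$ and $f^*y$ vanish along the component, so $f^*\Omega$ is regular at its general point. Hence $f^*\Omega$ is a section of $\Omega^2_{\mathcal C}(\log\mathcal C_0)$.

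This sheaf maps onto $\pi^*\Omega^1_M(\log t)\otimes\omega_{\mathcal C/M}$. So contraction with a logarithmic vector field $v$ on $M$ gives a section $\eta_v$ of $\omega_{\mathcal C/M}$. We restrict these sections to the fiber $C_0$ over a general point of $\{t=0\}$, and put $Z=f(C_0)$.

Let $\Gamma$ be a non-contracted component of $C_0$ whose image is not in $D$. The form $f^*\Omega$ is regular at a general point of $\Gamma$, so $\eta_{t\partial_t}$ vanishes on $\Gamma$. For $v=\sum a_i\partial_{s_i}$, the form $\eta_v|_\Gamma$ is pulled back from $f(\Gamma)$. There it is the contraction of $\Omega$ with the normal displacement of $f(\Gamma)$ in the direction $v$.

Let $\Gamma$ be a component mapped onto a component of $D$. Then $\eta_{t\partial_t}|_\Gamma=k_\Gamma f^*\rho$, up to a global sign, where $k_\Gamma\ge1$ is the multiplicity of $f^*D$ along $\Gamma$. Such components exist, so $\eta_{t\partial_t}$ has a nonzero residue at some node. Therefore $C_0$ is not of compact type.

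{\bf Step 3.} Suppose that $\eta_v+b\,\eta_{t\partial_t}$, with $v=\sum a_i\partial_{s_i}$, has trace zero on $Z$. Looking at the components of $Z$ outside $D$, we see that none of them moves to first order in the direction $v$. The components of $D$ do not move either. Since $\{t=0\}$ is immersed in $|\gamma|$, we get $v=0$. The trace of $\eta_{t\partial_t}$ on each component of $D$ is a nonzero multiple of $\rho$, so $b=0$.

We have found $g$ sections of $\omega_{C_0}$ with independent traces. As $h^0(\omega_{C_0})=g$, the trace map $H^0(\omega_{C_0})\to H^0(\omega_Z)$ is injective. By duality, $H^1(\OO_Z)\to H^1(\OO_{C_0})$ is onto, and so is $\operatorname{Pic}^0Z\to\operatorname{Pic}^0C_0$. Passing to fundamental groups, we find that $H^1(Z;\Q)\to H^1(C_0;\Q)$ is onto. It remains to let $t$ tend to $0$ with the $s_i$ fixed.
\end{proof}

\subsection{Proof of Theorem \ref{thm:genus}}\label{sec:proofgenus}
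Blowing up a general point and pulling back $\beta$ does not change the Severi varieties. So we may assume $K_S^2=1$. Put $r=c(\beta)+g-1$.

Choose a family $(S_t)$ over a smooth curve $T$, with special fiber $S_0$ and whose general fiber is a general del~Pezzo surface. After a base change, a given component $W_t$ of $V_{\beta,g}(S_t)$ is the general fiber of an irreducible variety $\mathcal W$ proper over $T$.

Every component of the special fiber of $\mathcal W$ has dimension $r$. By (\ref{eq:count}), its general member is $C+kE$, where $C$ is a general member of a component $X$ of $V_{\beta-kE,g}(S_0)$. A stable map of genus $g$ whose image is $C+kE$, with $C$ integral of genus $g$, consists of the normalization of $C$ with rational trees attached. In particular it is of compact type. So the monodromy around any vertical divisor of $\mathcal W^\nu$ has finite order.

Apply Proposition \ref{prop:split} to one such $X$. Lift the resulting family $C+kE$ to stable maps that are limits of normalizations of general members of $\mathcal W$. The limit of these maps differs from the exposed map of the proposition only by rational trees and bridges. It has the same image, since $E\subset D$. Hence it is exposed.

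Lemma \ref{lem:purity} now gives a divisor $\Delta\subset\mathcal W^\nu$ with monodromy of infinite order, which must dominate $T$. For general $t$, the fiber $\Delta_t$ is a family of dimension $r-1$ of images of stable maps not of compact type. So $\sum g_i\le g-1$ in (\ref{eq:count}), and the other terms in the bracket vanish. The general member of $\Delta_t$ is thus integral of genus $g-1$. By its dimension, $\Delta_t$ fills a component of $V_{\beta,g-1}(S_t)$, which lies in $W_t$. \qed

\section{Monodromy on the nodes}\label{sec:mon}

\subsection{Attaching a smooth rational curve}
\begin{lemma}\label{lem:attach}
Let $\Gamma$ be a general member of a component of $V_{\gamma,0}(Y)$. Assume that $\Gamma$ is nodal and that $c(\gamma)\ge3$. Let $R$ be a smooth rational curve, general in its linear system, and put $m=\Gamma\cdot R$. Suppose that either
\begin{itemize}
\item $R^2\in\{1,2\}$ and $m\ge3$, or
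\item $R^2=0$, $m\ge6$, and $Y$ is a del~Pezzo surface.
\end{itemize}
Glue $\Gamma$ and $R$ at one of their intersection points. Then the smoothings of this map fill a component of $V_{\gamma+R,0}(Y)$ whose monodromy on the nodes is the full symmetric group. This component contains a tacnodal curve.
\end{lemma}
\begin{proof}
We first check three facts.
\begin{itemize}
\item[(a)] Every node of $\Gamma$ lies on a smooth member of $|R|$.
\item[(b)] As $R$ varies, the monodromy on $\Gamma\cap R$ is the full symmetric group.
\item[(c)] Some smooth member of $|R|$ avoids the nodes of $\Gamma$, is simply tangent to $\Gamma$ at one point, and is transverse to it elsewhere.
\end{itemize}
Since $N_\Gamma=\OO(c(\gamma)-2)$ separates points, each node is a general point of $Y$. This gives (a).

If $R^2\ge1$, then $|R|$ maps $Y$ birationally onto a plane or a quadric. It maps $\Gamma$ birationally onto a curve of degree $m\ge3$. Then (b) is the uniform position theorem, and a general tangent hyperplane gives (c).

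If $R^2=0$, consider the covering $\Gamma\to\PP^1$ defined by $|R|$. By Lemma \ref{lem:dim}(2), its critical points lie on smooth fibers. Let $x$ be a critical point. A section of $N_\Gamma$ with a simple zero at $x$ splits $x$ if its index is at least $3$. To first order, it fixes the critical value of $x$ and moves that of any critical point where it does not vanish. As $\Gamma$ is general, the covering is simply branched, with $2m-2$ critical values. This gives (b).

For (c) we need a critical fiber avoiding the nodes. If $c(\gamma)=3$, the Hodge index theorem shows that $\Gamma$ has at most $4<2m-2$ nodes. If $c(\gamma)\ge4$, suppose that the fiber through $x$ contains a node. Take a section with simple zeros at the two points above the node, and nonzero at $x$ if $x$ is not one of them. It fixes the node, and it either moves the critical value or turns the tangent line at $x$. This contradicts the generality of $\Gamma$.

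Now glue $\Gamma$ and $R$ at $y$. By Lemma \ref{lem:smooth}(1), the space of stable maps is smooth at this point, and its boundary is a smooth divisor $\{t=0\}$. The nodes of a smoothing correspond to the nodes of $\Gamma$ and to the set $I=(\Gamma\cap R)\setminus\{y\}$. Let $G$ be the monodromy group. Moving $R$ with $\Gamma$ fixed, we get from (b) that $G\supset\Sym(I)$, acting trivially on the nodes of $\Gamma$.

Let $\nu$ be a node of $\Gamma$. Move $(R,y)$ until $R$ is a smooth curve through $\nu$ and $y$ lies above $\nu$, on a branch transverse to $R$. In suitable local coordinates depending on the parameters, the two glued branches are smoothed to $uv=t$. The other branch $z\mapsto(u(z),v(z))$ meets this curve at the $k\ge2$ small solutions of $u(z)v(z)=t$. These correspond to $\nu$ and to $k-1$ elements of $I$.

The functions $u(0)$ and $v(0)$ of the parameters both vanish at our point, so $u(0)v(0)-t$ has differential $-dt$ there. Hence a small loop in a disc transverse to $\{t=0\}$ permutes the $k$ solutions cyclically. Its monodromy $\sigma$ preserves $I\cup\{\nu\}$, does not preserve $I$, and fixes the other nodes of $\Gamma$. Since $|I|\ge2$, the groups $\Sym(I)$ and $\sigma\Sym(I)\sigma^{-1}$ generate $\Sym(I\cup\{\nu\})$. This holds for every $\nu$, so $G$ is the full symmetric group.

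Finally, take $R$ as in (c) and glue at a transverse point. Moving $R$ destroys the tangency to first order. So the maps keeping the tacnode form a smooth hypersurface transverse to $\{t=0\}$, and its general member is tacnodal.
\end{proof}

\subsection{Minimal classes}
\begin{prop}\label{prop:min}
Let $S$ be a general del~Pezzo surface, and let $\beta$ be the class of an integral curve with $c(\beta)\ge3$. If $\beta\cdot\Lambda\ge3$ for every line $\Lambda$, then $\beta$ is full.
\end{prop}
\begin{proof}
By Theorem \ref{thm:genus}, Testa's theorem and Lemma \ref{lem:dim}, the variety $V_{\beta,0}(S)$ is irreducible with nodal general member, and (F3) holds. So we may assume $p_a(\beta)\ge2$. With two exceptions, we find $R$ such that $\gamma=\beta-R$ is nef, $\gamma^2>0$, and Lemma \ref{lem:attach} applies.

{\bf Degree at least $2$.} On $\PP^2$ and $X_1$ take $R=L$. On $\PP^1\times\PP^1$ take $R$ of bidegree $(1,1)$. In these cases the conditions follow at once from $p_a(\beta)\ge2$.

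On $X_k$ with $2\le k\le7$, the class $\beta+3K$ is nef, because the lines generate the cone of curves. Take $R=L$, so that $\gamma=(8;3,\dots,3)+(\beta+3K)$. For $k=7$ the first summand is the image of $L$ under the Geiser involution, and for $k<7$ it is a push-forward of this image. So it is nef and big, with $c\ge3$.

{\bf Degree $1$, with $\beta\ne-3K,-4K$.} Write $\beta=-3K+N$, where $N$ is nef and $c(N)\ge2$. The average of all conic classes is $-2K$, and these classes span the Picard group over $\Q$. So there is a conic class $R$ with $N\cdot R\le2c(N)$, and the inequality can be made strict unless $N$ is a multiple of $-K$.

For a line $\Lambda$, the class $\Lambda'=-2K-\Lambda$ is also a line, so $R\cdot\Lambda=4-R\cdot\Lambda'\le4$. To prove that $\gamma$ is nef, it suffices to show that $N\cdot\Lambda\ge1$ when $R\cdot\Lambda=4$. This is clear if $N$ is a multiple of $-K$. Otherwise $\Lambda'$ is a component of a fiber of $|R|$, and
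\[
N\cdot\Lambda'\le N\cdot R<2c(N)=N\cdot\Lambda+N\cdot\Lambda'.
\]
Moreover $c(\gamma)=1+c(N)\ge3$, $\gamma\cdot R\ge6$, and $\gamma^2\ge2c(N)-3+N^2>0$.

{\bf Degree $1$, with $\beta=-aK$ and $a\in\{3,4\}$.} Del~Pezzo surfaces of degree $1$ are the smooth sextics in $\PP(1,1,2,3)$ that avoid its two singular points. In coordinates $(x,y,z,w)$, put $f_3=w$, $f_4=xw-z^2$, and $\Sigma_a=\{f_a=0\}$.

Let $C=\{f_a=f_6=0\}$ be a nodal or tacnodal curve in $|\OO_{\Sigma_a}(6)|$ avoiding the singular points of $\Sigma_a$. The sextics $f_6+hf_a=0$ have base locus $C$. For general $h$ such a sextic is smooth, by Bertini's theorem off $C$ and by inspection of $df_6+h\,df_a$ along $C$. It is then a del~Pezzo surface containing $C$ as a member of $|-aK|$, and the admissible $h$ form a connected set. By Lemma \ref{lem:normal}, it suffices to find a family of nodal rational curves $C$ with full symmetric monodromy, and one tacnodal curve $C$.

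The surface $\Sigma_3$ is a quadric cone, and $\OO(6)=3H$ where $H$ is a plane section. Apply Lemma \ref{lem:attach} on its resolution, with $R=H$ and $\gamma=2H$.

On the resolution of $\Sigma_4$, the class $\OO(3)$ is anticanonical with square $6$. It contains nodal rational curves avoiding the exceptional locus, for example $w=y^2(x+y)$. Let $\Gamma_1$ and $\Gamma_2$ be two general ones, glued at one of their six intersection points. A smoothing has seven nodes. Blow up the node of $\Gamma_2$ and apply Lemma \ref{lem:attach} to $\Gamma=\Gamma_1$ and to the strict transform $R$ of $\Gamma_2$, which has $R^2=2$. We obtain a tacnodal curve, and all permutations fixing the node of $\Gamma_2$. By symmetry we also obtain those fixing the node of $\Gamma_1$. Together they generate the symmetric group.
\end{proof}

\section{Adding points}\label{sec:walls}

\subsection{One more point}
\begin{prop}\label{prop:add}
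Let $Y$ be $X_n$ or $\PP^1\times\PP^1$, and let $\beta'$ be a full class on $Y$. If $Y=X_n$, assume that $\beta'\cdot E_i\le2$ for $i\ge9$. Let $Y_p$ be the blow-up of $Y$ at $p$, and let $\beta=\beta'-mE_p$ with $m\in\{0,1,2\}$. If $c(\beta)\ge3$ and $p_a(\beta)\ge0$, then $\beta$ is full on $Y_p$ for very general $p$.
\end{prop}
\begin{proof}
Put $c=c(\beta)$.

{\bf Step 1.} Let $U_g$ be the variety of pairs $(C,p)$, where $C$ is a nodal curve of genus $g$ in $|\beta'|$ and $p$ is a point of multiplicity $m$ on $C$. If it is not empty, it is irreducible, because $\beta'$ is full. By Lemma \ref{lem:smooth}(2) it dominates $Y$. Since $p_a(\beta)\ge0$, the variety $U_0$ is not empty.

As $p$ varies, a component of $V_{\beta,g}(Y_p)$ sweeps out a family of pairs of dimension $c+g+1$. Forgetting $p$ lowers the dimension by $2-m$, which leaves $\dim V_{\beta',g}(Y)$. So the general pair of this family lies in $U_g$. Consequently the components of $V_{\beta,g}(Y_p)$ are those of the general fiber of $U_g\to Y$. The motion of $p$ permutes them transitively.

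{\bf Step 2.} We show that $V_{\beta,0}(Y_p)$ is irreducible. Let $\overline U$ be the closure of $U_0$ in the space of stable maps to the surfaces $Y_p$. Let $\overline U{}^\nu\to Y'\to Y$ be the Stein factorization of its normalization. We must prove that $Y'=Y$.

The surface $Y$ is simply connected. By purity of the branch locus, it suffices to prove that $Y'\to Y$ is \'etale at each point $y'$ above a very general point $p$ of each curve $\Theta\subset Y$. For this it is enough to find a map $f$ above $y'$ at which the space of stable maps is smooth over $Y$, since we then get a local section of $Y'\to Y$ through $y'$.

The images of the maps above $y'$ form a family of dimension at least $c-1$, being a limit of such families. Choose $f$ with general image in it. The conclusions of Lemma \ref{lem:small} hold on $Y$, trivially so for $\PP^1\times\PP^1$. By (\ref{eq:count}), the image of $f$ is
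\[
C+\sum e_i\widetilde\Gamma_i,
\]
where $C$ is a general rational curve with $c(C)=c$ and the $\widetilde\Gamma_i$ are rational curves with $c=0$. By Lemma \ref{lem:dim}, the curve $C$ is immersed, and its branches meet the $\widetilde\Gamma_i$ transversally at smooth points of their union.

Each $\widetilde\Gamma_i$ is the strict transform of a curve $\Gamma_i\subset Y$ with multiplicity $c(\Gamma_i)\ge1$ at $p$. Since $C\cdot E_p\ge0$, we have
\[
\sum e_i\,c(\Gamma_i)\le m\le2.
\]
There are countably many rational curves on $Y$ with $c=1$, and countably many non-immersed ones with $c=2$. As $p$ is very general on $\Theta$, only three cases remain.
\begin{itemize}
\item[(i)] There is no $\Gamma_i$.
\item[(ii)] There is a single one, immersed, with $c(\Gamma_1)=2$ and $e_1=1$.
\item[(iii)] There is a single one, namely $\Gamma_1=\Theta$, with $c(\Theta)=1$ and $e_1\le2$.
\end{itemize}
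In case (iii) the curve $\Theta$ is nodal. Indeed, either it is one of the $E_j$, or no $E_j$ occurs in the image of $f$. In the latter case $\Theta\cdot E_j\le\beta'\cdot E_j$ for all $j$, and Lemma \ref{lem:small}(3) applies. Thus in cases (ii) and (iii), $\widetilde\Gamma_1$ is an immersed rational curve with normal bundle $\OO(-2)$. It is the vanishing cycle of the degeneration.

Suppose that $e_1=2$, and that a single tail of $f$ factors with degree $2$ through the normalization of $\widetilde\Gamma_1$. We show that this is impossible. The normalization of $\Theta$ has a tubular neighborhood $\mathcal N$, immersed in $Y$, in which it is a $(-1)$-curve. Contract it to a smooth point $o$.

Let $f_t$ be general maps of $U_0$ converging to $f$, with nodes at points $p_t$. A small circle on $C$ around the attaching point of the tail cuts off a disc $\Delta_t$ in the domain of $f_t$, and this disc lifts to $\mathcal N$. After the contraction, $C$ gives a smooth branch through $o$. Choose a function $u$ vanishing at $o$ which is a coordinate on this branch. By the argument principle, $u$ takes each small value exactly once on $\Delta_t$. But $C\cdot E_p=0$, so both points of $f_t$ above $p_t$ lie in $\Delta_t$. They have the same image in $\mathcal N$, because $p$ is a smooth point of $\Theta$. This is a contradiction.

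So every component of the domain of $f$ other than $C$ is a copy of the normalization of $\widetilde\Gamma_1$. It is attached either to $C$, or to another copy along the other branch of a node of $\widetilde\Gamma_1$. In all cases $f$ is an immersion, and $H^1(\OO(-2)(y))=0$. Lemma \ref{lem:smooth}(1) gives the required smoothness.

{\bf Step 3.} Since $\beta'$ is full, the monodromy of $U_0$ on the nodes other than $p$ is the full symmetric group. Suppose that $p_a(\beta)\ge2$. A tacnodal curve in $|\beta'|$ has a point of multiplicity $m$ distinct from its tacnode, because $p_a(\beta')\ge3$ when $m=2$. Blowing up this point gives a tacnodal curve of class $\beta$. By Lemma \ref{lem:normal}, (F1) and (F2) hold on $Y_p$.

By (F1), exactly one component of $V_{\beta,g}(Y_p)$ contains $V_{\beta,0}(Y_p)$. This component is preserved by the motion of $p$. By Step 1 there is no other component, which proves (F3).
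\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We prove that $\beta$ is full, by induction on the Picard number. We allow the surface to be $\PP^1\times\PP^1$.

If $n\ge9$, contract $E_n$. If $n\le8$ and some line $\Lambda$ satisfies $\beta\cdot\Lambda\le2$, contract $\Lambda$. In both cases our surface is the blow-up of $X_{n-1}$ or $\PP^1\times\PP^1$ at a very general point. The image of $\beta$ still satisfies the hypotheses, and Proposition \ref{prop:add} applies. If there is no such line, Proposition \ref{prop:min} applies. \qed

\section{Special del~Pezzo surfaces}\label{sec:dp}

\subsection{Proof of Theorem \ref{thm:dp}}
The classes with $c(\beta)\le2$ were listed in the proof of Lemma \ref{lem:dim}. The case $g=p_a(\beta)$ is trivial. Apart from the two exceptions, two cases remain. For $\beta=-K+\Lambda$ and $g=0$, the Severi variety is dual to the smooth branch quartic of a del~Pezzo surface of degree $2$. For $\beta=-2K$ and $g=1$, it is dual to the branch curve on the quadric cone. Both are irreducible.

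Assume now that $c(\beta)\ge3$, and put $r=c(\beta)+g-1$. Place $S$ as the special fiber of a family of del~Pezzo surfaces over a smooth curve $T$, with general fiber general. By Theorem \ref{thm:main}, the Severi varieties of the general fibers sweep out an irreducible variety $\mathcal V$, proper over $T$. It contains every component of $V_{\beta,g}(S)$, since the general member of such a component is unobstructed.

We claim that $\mathcal V^\nu$ is smooth over $T$ along its special fiber, outside a subset of codimension $2$ in this fiber. Let $w$ be a point whose curve $Z$ is general in a family of dimension at least $r-1$, and let $f$ be a stable map above $w$. The bracket in (\ref{eq:count}) is at most $1$. Since $c(\beta)\ge3$, the curve $Z$ is reduced, and there are three cases.

\begin{itemize}
\item $Z$ is a general integral curve of genus $g-1$. It is nodal by Lemma \ref{lem:dim}, and Lemma \ref{lem:smooth}(2) gives the claim.
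\item $Z$ is integral of genus $g$. Then $N_Z/\mathrm{torsion}$ has at least $r-1>g$ independent sections, so $H^1(N_Z)=0$.
\item $Z=\Gamma_1+\Gamma_2$, where both curves are general in their Severi varieties, their genera add up to $g$, and $c(\Gamma_1)\ge2$. Then $f$ glues their normalizations at one transverse intersection. The curve $\Gamma_2$ is immersed unless it is a cuspidal anticanonical curve, in which case $N_{\Gamma_2}/\mathrm{torsion}=\OO(-2)$. In either case $H^1(N_{\Gamma_2}(y))=0$.
\end{itemize}

In the last two cases, the space of stable maps is smooth over $T$ at $f$, by Lemma \ref{lem:smooth}(1). Near $f$ it maps birationally and with finite fibers to $\mathcal V$. So it is locally isomorphic to $\mathcal V^\nu$, and the claim follows.

Cut $\mathcal V^\nu$ by $r-1$ general hyperplanes. By Bertini's theorem we get an irreducible surface over $T$, with irreducible general fiber and smooth special fiber. The special fiber is connected by Zariski's connectedness theorem, so it is irreducible. It has a component in each component of the special fiber of $\mathcal V^\nu$. Hence $V_{\beta,g}(S)$ is irreducible. \qed

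\subsection{The two exceptions}
\begin{exa}\label{ex}
On a general surface of degree $1$, the variety $V_{-K,0}$ consists of twelve points, while $V_{-2K,0}$ is irreducible by \cite{Tes}. The latter can be reducible on a special surface.

Take general binary forms $A_2$ and $A_3$ of degrees $2$ and $3$. The surface
\[
w^2=z^3+A_2(x^2,y^2)\,z+A_3(x^2,y^2)
\]
is smooth and has the involution $\iota:x\mapsto-x$. Let $z=\lambda u+\mu v$ be a general tangent line to the plane cubic $z^3+A_2(u,v)z+A_3(u,v)=0$. Then $z=\lambda x^2+\mu y^2$ cuts out an integral rational curve with two nodes. These curves fill a component of $V_{-2K,0}$, and all of them are $\iota$-invariant.

On the other hand, $V_{-2K,0}$ contains every pair of lines $\Lambda+\Lambda'\in|-2K|$. Indeed, such a pair glued at one point moves in a family of stable maps of dimension at least $1$, and there are only finitely many pairs. If all pairs were invariant, $\iota$ would send each root of $E_8$ to plus or minus itself. It would then be the identity or the Bertini involution, which it is not. So $V_{-2K,0}$ has another component.
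\end{exa}

\begin{thebibliography}{BLRT}
\bibitem[AB]{AB} D.~Abramovich, A.~Bertram, \emph{The formula $12=10+2\times1$ and its generalizations: counting rational curves on $\mathbf F_2$}, Contemp. Math. 276 (2001).
\bibitem[BLRT]{BLRT} R.~Beheshti, B.~Lehmann, E.~Riedl, S.~Tanimoto, \emph{Rational curves on del Pezzo surfaces in positive characteristic}, arXiv:2110.00596.
\bibitem[Bru]{Bru} E.~Brugall\'e, \emph{Surgery of real symplectic fourfolds and Welschinger invariants}, arXiv:1601.05708.
\bibitem[BP]{BP} E.~Brugall\'e, N.~Puignau, \emph{On Welschinger invariants of symplectic $4$-manifolds}, Comment. Math. Helv. 90 (2015).
\bibitem[BLC]{BLC} A.~Bruno, M.~Lelli-Chiesa, \emph{Irreducibility of Severi varieties on K3 surfaces}, preprint (2021).
\bibitem[CH]{CH} L.~Caporaso, J.~Harris, \emph{Counting plane curves of any genus}, Invent. Math. 131 (1998).
\bibitem[CHT]{CHT} K.~Christ, X.~He, I.~Tyomkin, \emph{The irreducibility of Hurwitz spaces and Severi varieties on toric surfaces}, arXiv:2501.16238.
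\bibitem[DS]{DS} T.~Dedieu, E.~Sernesi, \emph{Equigeneric and equisingular families of curves on surfaces}, arXiv:1410.4221.
\bibitem[DM]{DM} R.~Donagi, E.~Markman, \emph{Spectral covers, algebraically completely integrable Hamiltonian systems, and moduli of bundles}, Lecture Notes in Math. 1620 (1996).
\bibitem[GP]{GP} L.~G\"ottsche, R.~Pandharipande, \emph{The quantum cohomology of blow-ups of $\PP^2$ and enumerative geometry}, J. Differential Geom. 48 (1998).
\bibitem[GLS]{GLS} G.-M.~Greuel, C.~Lossen, E.~Shustin, \emph{Geometry of families of nodal curves on rational surfaces}, arXiv:alg-geom/9601020.
\bibitem[Har]{Har} J.~Harris, \emph{On the Severi problem}, Invent. Math. 84 (1986).
\bibitem[dJO]{dJO} A.~J.~de Jong, F.~Oort, \emph{On extending families of curves}, J. Algebraic Geom. 6 (1997).
\bibitem[Kei]{Kei} T.~Keilen, \emph{Irreducibility of equisingular families of curves}, Trans. Amer. Math. Soc. 355 (2003).
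\bibitem[Ran]{Ran} Z.~Ran, \emph{Families of plane curves and their limits: Enriques' conjecture and beyond}, Ann. of Math. 130 (1989).
\bibitem[Tan]{Tan} A.~Tannenbaum, \emph{Families of algebraic curves with nodes}, Compositio Math. 41 (1980).
\bibitem[Tes]{Tes} D.~Testa, \emph{The irreducibility of the spaces of rational curves on del Pezzo surfaces}, J. Algebraic Geom. 18 (2009); for degree $1$, see the longer version arXiv:math/0609355.
\bibitem[Tyo]{Tyo} I.~Tyomkin, \emph{On Severi varieties on Hirzebruch surfaces}, arXiv:math/0607807.
\bibitem[Vak]{Vak} R.~Vakil, \emph{Counting curves on rational surfaces}, Manuscripta Math. 102 (2000).
\end{thebibliography}
\end{document}
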